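\documentclass[12pt]{article}
\usepackage[authoryear,round]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec}
\usepackage[margin=1.25in]{geometry}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{1em}{}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Multiplicities of Divisors on Very General Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $(A,\Theta)$ is a very general principally polarized complex abelian variety of dimension $g$, and that we wish to know how singular a divisor in $|m\Theta|$ can be. For large $m$, counting parameters produces a point of multiplicity about $mg/e$. A theorem of Ein and Lazarsfeld rules out multiplicities above $mg$. We close this gap by showing that the parameter count is asymptotically correct: the supremum of the multiplicity divided by $m$ is $g/e+O(\sqrt g\log g)$. More generally, for a very general polarized abelian variety $(A,L)$ of any type and any number $r$ of very general points, the supremum of the average multiplicity divided by $m$ exceeds $(L^g/r)^{1/g}$ by a factor of at most $1+O(g^{-1/2}\log g)$. The implied constant is absolute. The proof constructs period lattices for which balls of nearly critical volume overlap only quasi-polynomially often, and removes the cost of this overlap by intersecting a divisor with its derivatives.
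\end{abstract}

\section{Introduction}
The standard way to produce a singular divisor is to count parameters. If $L$ is an ample line bundle on a smooth projective variety of dimension $g$ and $t<(L^g/r)^{1/g}$, then, for large $m$, some member of $|mL|$ has multiplicity at least $mt$ at $r$ prescribed points. It is much harder to show that one cannot do better when the data are general. For sufficiently many points in projective space, this is the subject of the conjectures of \citet{Nagata} and \citet{Iarrobino}. For one point, the supremum of the attainable $t$ is known as the Nakayama constant, or width, of $L$ \citep[see][]{AmbroIto}.

On a principally polarized abelian variety $(A,\Theta)$, this constant measures the singularities of pluri-theta divisors. The parameter count bounds it below by $(g!)^{1/g}\sim g/e$. In the other direction, \citet{Kollar} showed that $\Theta$ has multiplicity at most $g$ at every point, and \citet{EL} showed that members of $|m\Theta|$ have multiplicity at most $mg$. Products of elliptic curves attain these bounds. There are refinements under additional hypotheses \citep{Hacon,DebarreHacon,Lozovanu}. We know of none that lowers the leading term $g$ for all $m$ at once, even when $(A,\Theta)$ is very general.

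A second approach uses the geometry of the period lattice. \citet{Lazarsfeld} observed that a large embedded ball limits the multiplicities of subvarieties, and \citet{BuserSarnak} and \citet{Bauer} constructed abelian varieties that contain large balls. This gives good bounds for curves. However, an embedded ball fills an exponentially small fraction of the torus, and the resulting bound for divisors is too large by an exponential factor.

In this work we show that the parameter count is asymptotically sharp. Let $(A,L)$ be a very general polarized abelian variety of any type, and let $x_1,\ldots,x_r$ be very general points. We prove that every effective divisor $E$ numerically equivalent to $mL$ satisfies
\begin{equation}\label{eq:main}
\frac1r\sum_{i=1}^r\mult_{x_i}E\le m\left(\frac{L^g}{r}\right)^{1/g}\left(1+C\,\frac{\log g}{\sqrt g}\right),
\end{equation}
where $C$ is an absolute constant.

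The proof has two parts. First, we allow the ball to overlap itself in the torus, as in list decoding. Bounds of this kind have been studied for unrestricted lattices \citep{ZhangVatedka,ORW}, but we need them for lattices that satisfy the Riemann relations with a prescribed type. Second, we replace the divisor by a cycle of moderately large codimension, for which the overlap matters little. The cycle is obtained by differentiation, a technique that comes from Diophantine approximation \citep[e.g.,][]{Faltings}. It was brought to local positivity by \citet{EKL} and \citet{Nakamaye}, and applied to theta divisors by \citet{Lozovanu}.

\subsubsection*{Organization of article.}
Section~\ref{sec:setup} introduces two conditions on an abelian variety and the multiplicity bounds that they imply. Section~\ref{sec:lattice} constructs abelian varieties that satisfy these conditions. Section~\ref{sec:main} states the main theorem, and Section~\ref{sec:disc} discusses its scope. Appendix~\ref{app:facts} lists the classical results that we use. Appendix~\ref{app:proofs} contains the proofs.

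\section{Problem setup}\label{sec:setup}
\subsection{Notation and genericity conditions}
We work over $\C$ and assume that $g\ge2$. A type is a matrix $D=\operatorname{diag}(d_1,\ldots,d_g)$ of positive integers with $d_1\mid\cdots\mid d_g$. Every polarized abelian variety $(A,L)$ of type $D$ has the form
\[
A=\C^g/\Lambda,\qquad \Lambda=\tau\Z^g+D\Z^g,
\]
where $\tau$ belongs to the Siegel upper half space $\mathfrak H_g$ and $c_1(L)$ is given by the Hermitian form $H(z,w)=z^\top(\operatorname{Im}\tau)^{-1}\bar w$. We use $H$ to measure lengths and volumes on $A$ and its universal cover. A property holds for very general $(A,L,x_1,\ldots,x_r)$ if it holds outside a countable union of proper closed analytic subsets of $\mathfrak H_g\times(\C^g)^r$.

Let $a=(d_1\cdots d_g)^{1/g}$ and $\nu=(L^g)^{1/g}=(g!)^{1/g}a$. Stirling's inequalities give
\begin{equation}\label{eq:stirling}
1\le\left(\frac{e\nu}{ga}\right)^g\le e\sqrt g.
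\end{equation}
Throughout, $E$ is an effective divisor, $m$ is a positive integer, and $\equiv$ denotes numerical equivalence. For an irreducible subvariety $Z$, we write $\mult_ZE$ for the multiplicity of $E$ at a general point of $Z$. The Nakayama constant is
\[
\mu(L)=\sup\left\{\frac{\mult_0E}{m}: m\ge1,\ E\equiv mL\right\}.
\]
By translation, the origin can be replaced by any other point.

Our first condition holds for very general $(A,L)$ by a theorem of \citet{Mattuck}.
\begin{enumerate}[label=G\arabic*),ref=G\arabic*,series=conds]
\item\label{G1} For each $1\le c\le g$, every rational Hodge class of degree $2c$ on $A$ is a multiple of $c_1(L)^c$.
\end{enumerate}
Our second condition depends on a radius $R>0$ and an integer $\ell\ge1$.
\begin{enumerate}[resume*=conds]
\item\label{G2} Every closed ball of radius $R$ in $\C^g$ contains at most $\ell$ points of $\Lambda$.
\end{enumerate}
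Equivalently, the projection from a ball of radius $R$ to $A$ is at most $\ell$-to-one. The case $\ell=1$ is that of an embedded ball.

\subsection{Multiplicity formula}
We first give a bound that uses only \ref{G1}. Adding \ref{G2} then gives a family of bounds, one for each codimension.

\begin{lemma}\label{lem:bound}
Suppose that \ref{G1} holds.
\begin{enumerate}[label=(\roman*)]
\item If $E\equiv mL$ and $Z$ is an irreducible subvariety of codimension $c\ge1$, then $\mult_ZE\le cam$.
\item If \ref{G2} also holds, then, for every integer $1\le c\le g-1$,
\begin{equation}\label{eq:family}
\mu(L)\le(c-1)a+\nu\left[\ell\left(\frac{\nu}{\pi R^2}\right)^{g-c}\right]^{1/c}.
\end{equation}
\end{enumerate}
\end{lemma}
We prove this lemma in Appendix~\ref{app:bound}. For principal polarizations, part (i) is due to \citet{EL}, who do not need \ref{G1}. Taking $c=g$ in part (i) gives $\mu(L)\le ga\le e\nu$. Our aim is to remove the factor $e$.

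\begin{remark}
The two terms in (\ref{eq:family}) pull in opposite directions. The first is the cost of differentiating $E$, and is at most $(ec/g)\nu$. The second contains the loss from the lattice, but only through its $c$-th root. If that loss is $e^{o(g)}$, then a suitable $c=o(g)$ gives $\mu(L)\le(1+o(1))\nu$.
\end{remark}

\section{Construction of the period lattice}\label{sec:lattice}
\subsection{Procedure}
For a lattice $W\subset\R^g$, let $W^*$ be its dual, $\det W$ its covolume, and $\lambda(W)$ the length of its shortest nonzero vector. For a discrete set $W$, let
\[
\vartheta(W)=\sum_{\xi\in W}\exp(-\pi|\xi|^2/e^2).
\]
Write $\Delta=D/a$, so that $\det\Delta=1$. For large $g$, we choose $\tau$ in four steps.
\begin{enumerate}
\item\label{step1} Choose $B\in\frac14\SL_g(\R)$ so that the lattices $V=B\Z^g$ and $U=B^{-\top}\Delta\Z^g$ satisfy
\begin{equation}\label{eq:UV}
\lambda(V)\ge\frac{\sqrt g}{20},\quad \lambda(U^*)\ge\frac{\sqrt g}{20},\quad \lambda(U)\ge\frac{4\sqrt g}{5},\quad \vartheta(V^*)\le2.
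\end{equation}
Note that $\det U\det V=1$.
\item\label{step2} Let $\mathcal P$ be the set of powers of two in $[400\log g,\ g/2000]$. For $p\in\mathcal P$, define $s_p,\rho_p>0$ by
\[
s_p^2=\exp\left(-1-\frac{2\log g}{p}\right),\qquad \rho_p^2=\frac{gs_p^2}{\pi}.
\]
\item\label{step3} Choose a real symmetric matrix $S$ so that the lattice
\[
\Gamma_S=\{(u+Sv,\,v):u\in U,\ v\in V\}\subset\R^g\times\R^g
\]
has the following property. For every $p\in\mathcal P$, no closed ball of radius $\rho_p$ contains $p+1$ points of $\Gamma_S$ whose second components are affinely independent.
\item\label{step4} Let $\tau_0=aB^\top(S+iI)B$, and choose $\tau$ close to $\tau_0$ so that \ref{G1} holds.
\end{enumerate}

\subsection{Overlap bound}
The next theorem says that these choices can be made, and that the resulting loss in (\ref{eq:family}) is quasi-polynomial in $g$.

\begin{theorem}\label{thm:lattice}
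There are absolute constants $g_0$ and $C_0$ with the following property. For every $g\ge g_0$ and every type $D$, some $(A,L)$ of type $D$ satisfies \ref{G1} and \ref{G2} with
\[
\pi R^2\le\nu\qquad\text{and}\qquad \ell\left(\frac{\nu}{\pi R^2}\right)^g\le\exp(C_0\log^2g).
\]
\end{theorem}
The proof is in Appendix~\ref{app:lattice}. The quantity $(\pi R^2/\nu)^g$ is the volume of the ball divided by the volume of $A$, and so is the average number of lattice points in a ball of radius $R$. The theorem therefore compares the largest number of points in a ball with the average number.

\subsubsection*{Idea of the proof.}
In Step~\ref{step3} we average over the real part of the period matrix, following \citet{BuserSarnak} and \citet{Bauer}. We count only independent tuples of lattice points, a device used for linear codes by \citet{ZyablovPinsker}. The symmetry of $S$ creates correlations even among these points. The frequencies responsible for the correlations lie in a subspace of dimension $p$, and so contribute little.

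After Step~\ref{step3}, the second components of the points in a ball of radius $\rho_p$ span an affine subspace of dimension less than $p$. This alone bounds their number by $15^p$, which is weak when $p$ is comparable to $g$. We improve it by moving the center at random within the subspace, in the manner of the Elias--Bassalygo argument \citep{Bassalygo}. A polynomial fraction of the points then falls in a ball of radius $\rho_{p/2}$. We repeat this step $O(\log g)$ times.

\section{Sharpness of the parameter count}\label{sec:main}
Combining the preceding results gives our main theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $g\ge2$, let $r\ge1$, and let $(A,L,x_1,\ldots,x_r)$ be very general of any given type. Then (\ref{eq:main}) holds for every $m\ge1$ and every effective divisor $E\equiv mL$. In particular, a very general principally polarized abelian variety satisfies
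\[
\mu(\Theta)=\frac ge+O(\sqrt g\log g).
\]
\end{theorem}

The theorem also controls unequal multiplicities. Call $(t_1,\ldots,t_r)\in[0,\infty)^r$ attainable if, for some $m$, there is an effective divisor $E\equiv mL$ with $\mult_{x_i}E\ge mt_i$ for all $i$. Let $\|t\|_g=(\sum_it_i^g)^{1/g}$.

\begin{corollary}\label{cor:cone}
For very general $(A,L,x_1,\ldots,x_r)$, every $t$ with $\|t\|_g<\nu$ is attainable, and every attainable $t$ satisfies
\[
\|t\|_g\le\nu\left(1+C\,\frac{\log g}{\sqrt g}\right)(1+\log r)^{1/g}.
\]
\end{corollary}
Both results are proved in Appendix~\ref{app:main}. For $r\le\exp(\exp\sqrt g)$, the corollary determines the whole set of attainable multiplicities up to a dilation by $1+O(g^{-1/2}\log g)$.

\begin{remark}
The error term in (\ref{eq:main}) cannot be dropped for all $g$. A very general principally polarized abelian surface contains a curve in $|4\Theta|$ with a point of multiplicity $6$ \citep{Steffens}, so that $\mu(\Theta)\ge3/2>\sqrt2$.
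\end{remark}

\section{Discussion}\label{sec:disc}
We have shown that, on a very general abelian variety of large dimension, no divisor is appreciably more singular than a parameter count predicts. The error is uniform in the degree of the divisor, the type of the polarization and the number of points.

The result is asymptotic in $g$. It does not determine $\mu(L)$ in any fixed dimension, and it leaves open whether $\mu(L)=\nu$ for all large $g$. We have not optimized the constants, and those in the proof improve on the bound $ga$ only when $g$ is very large. The factor $g^{-1/2}$ comes from balancing the two terms in (\ref{eq:family}), so a better lattice of the same kind would mainly affect the logarithm.

Finally, Lemma~\ref{lem:bound} applies to individual abelian varieties. For principal polarizations, condition \ref{G1} can be dropped from part (ii), since it enters only through part (i), which \citet{EL} proved in general. The bound (\ref{eq:family}) then depends only on the period lattice.

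\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

\section*{Appendix}
\section{Classical results used in the proofs}\label{app:facts}
\begin{enumerate}[label=F\arabic*),ref=F\arabic*]
\item\label{F1} If $L$ is ample on $A$, then $|2L|$ has no base points and $h^0(mL)=m^gL^g/g!$. Every line bundle numerically equivalent to $mL$ is a translate of $mL$. The sections of $mL$ are the entire functions $\sigma$ such that
\[
\sigma(z+\gamma)=\chi(\gamma)^m\exp\left(m\pi H(z,\gamma)+\tfrac{m\pi}{2}H(\gamma,\gamma)\right)\sigma(z),\qquad\gamma\in\Lambda,
\]
where $\chi$ is the semicharacter of $L$ \citep[Chapters 2--4]{BL}.
\item\label{F2} For each type, \ref{G1} holds outside a countable union of proper closed analytic subsets of $\mathfrak H_g$ (\citealp{Mattuck}; \citealp[Section 17.4]{BL}).
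\item\label{F3} If an effective cycle $Y$ and an effective divisor $F$ meet properly on a smooth variety, then $\mult_x(F\cdot Y)\ge\mult_xF\cdot\mult_xY$ at every point $x$ \citep[Section 12.4]{Fulton}.
\item\label{F4} An effective analytic $k$-cycle $Y$ in $\C^g$ has volume at least $\mult_0Y\cdot(\pi R^2)^k/k!$ in the ball of radius $R$ about the origin (Lelong's inequality). An effective $k$-cycle $Y$ on $A$ has volume $(L^k\cdot Y)/k!$ (Wirtinger's formula). See \citet[Sections 13--15]{Chirka}.
\item\label{F5} If $W$ is drawn from the $\SL_g(\R)$-invariant probability measure on lattices of covolume one and $f\ge0$ is Borel measurable, then the mean of $\sum_{w\in W\setminus\{0\}}f(w)$ is $\int_{\R^g}f$ \citep{Siegel}.
\end{enumerate}

\section{Proofs}\label{app:proofs}
\subsection{Multiplicity formula (Lemma~\ref{lem:bound})}\label{app:bound}
We begin with two lemmas. The first turns the derivatives of a theta function into a linear system.

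\begin{lemma}\label{lem:deriv}
Let $E\equiv mL$ and let $n\ge0$ be an integer. There is a linear system of divisors numerically equivalent to $(m+2)L$ whose base locus is $\{x:\mult_xE>n\}$, and each of whose members has multiplicity at least $\mult_xE-n$ at every point $x$.
\end{lemma}
\begin{proof}
After replacing $L$ by a translate, we may assume that $E$ is the divisor of a section $\sigma$ of $mL$. For a section $\eta$ of $2L$, define
\[
\Phi_\eta(z,y)=\sigma(z+y)\,\eta(z-my/2),\qquad z,y\in\C^g.
\]
When $z$ is replaced by $z+\gamma$, the terms involving $y$ in the two factors of automorphy are $m\pi H(y,\gamma)$ and $-m\pi H(y,\gamma)$. These cancel. Hence $\Phi_\eta(\cdot,y)$ is a section of $(m+2)L$ for each $y$, and so is each derivative $\partial_y^\alpha\Phi_\eta(\cdot,0)$.

Take the linear system spanned by these derivatives for all $|\alpha|\le n$ and all $\eta$. By the Leibniz rule, $\partial_y^\alpha\Phi_\eta(\cdot,0)$ equals $\eta\,\partial^\alpha\sigma$ plus a combination of lower order derivatives of $\sigma$ with holomorphic coefficients. This gives the multiplicity bound, and shows that every $x$ with $\mult_xE>n$ is a base point.

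If $\mult_xE\le n$, choose $\alpha$ with $|\alpha|=\mult_xE$ and $\partial^\alpha\sigma(x)\ne0$. By \ref{F1}, we can also choose $\eta$ with $\eta(x)\ne0$. The corresponding section does not vanish at $x$.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $1\le c\le g$ and $E\equiv mL$. Suppose that $\mult_ZE\le iam$ for every irreducible $Z$ of codimension $i$ with $1\le i<c$. Then there is an effective cycle $Y$ of codimension $c$ such that $L^{g-c}\cdot Y=(m+2)^cL^g$ and, for all $x$,
\[
\mult_xY\ge\prod_{j=0}^{c-1}\max\{\mult_xE-jam,\,0\}.
\]
\end{lemma}
\begin{proof}
Let $Y_0=A$, and suppose that an effective cycle $Y_j$ of codimension $j<c$ has been defined. Apply Lemma~\ref{lem:deriv} with $n=\lfloor jam\rfloor$. The base locus is $\{x:\mult_xE>jam\}$. It is a proper closed subset of $A$, and by hypothesis it has no component of codimension at most $j$. A general member $F_j$ of the system therefore contains no component of $Y_j$. Let $Y_{j+1}=F_j\cdot Y_j$. By \ref{F3}, the cycle $Y=Y_c$ has the stated properties.
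\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bound}]
\textit{Part (i).} We first bound the degree of $Z$ from below. By \ref{G1}, $[Z]=\beta\,c_1(L)^c$ for some $\beta>0$. In a suitable integral basis of $H^1(A,\Z)$,
\[
c_1(L)=\sum_{i=1}^gd_i\,dx_i\wedge dy_i.
\]
The coefficient of $dx_1\wedge dy_1\wedge\cdots\wedge dx_c\wedge dy_c$ in $[Z]$ is $\beta\,c!\,d_1\cdots d_c$, and this must be an integer. Since the $d_i$ are nondecreasing, $d_1\cdots d_c\le a^c$. Hence
\begin{equation}\label{eq:deg}
L^{g-c}\cdot Z\ge\frac{L^g}{c!\,a^c}.
\end{equation}

We now argue by induction on $c$, for all $E$ simultaneously. Suppose that $t=\mult_ZE/m$ exceeds $ca$. By the induction hypothesis, which is vacuous when $c=1$, Lemma~\ref{lem:cycle} applies to $NE$ for each positive integer $N$. The resulting cycle has codimension $c$, and has multiplicity at least $(Nm)^c\prod_{j=0}^{c-1}(t-ja)>0$ at a general point of $Z$. It therefore contains $Z$ with at least this coefficient. Comparing degrees and using (\ref{eq:deg}) gives
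\[
(Nm)^c\prod_{j=0}^{c-1}(t-ja)\le(Nm+2)^c\,c!\,a^c.
\]
Letting $N\to\infty$, we obtain $\prod_{j=0}^{c-1}(t-ja)\le c!\,a^c$. This contradicts $t>ca$.

\textit{Part (ii).} Let $Y$ be an effective $k$-cycle on $A$ with $k\ge1$, and let $\widetilde Y$ be its pullback to $\C^g$. By \ref{G2}, the ball of radius $R$ about the origin covers each point of $A$ at most $\ell$ times. The volume of $\widetilde Y$ in this ball is thus at most $\ell\vol(Y)$. By \ref{F4},
\begin{equation}\label{eq:lelong}
(\pi R^2)^k\mult_0Y\le\ell\,(L^k\cdot Y).
\end{equation}
Let $E\equiv mL$ and $t=\mult_0E/m$. We may assume that $t>(c-1)a$. By part (i), Lemma~\ref{lem:cycle} applies to $NE$. Applying (\ref{eq:lelong}) to the resulting cycle gives
\[
(\pi R^2)^{g-c}(Nm)^c\,[t-(c-1)a]^c\le\ell\,(Nm+2)^c\,\nu^g.
\]
Letting $N\to\infty$ and solving for $t$ proves (\ref{eq:family}).
\end{proof}

\subsection{Overlap bound (Theorem~\ref{thm:lattice})}\label{app:lattice}
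In this section, ``large $g$'' means that $g$ exceeds an absolute constant. We repeatedly use the volume bound for packings: a ball of radius $\rho$ in dimension $k$ contains at most $(1+2\rho/b)^k$ points at mutual distances at least $b$. For all $p\in\mathcal P$, we have
\begin{equation}\label{eq:srho}
s_p\ge1/e\qquad\text{and}\qquad\rho_p\le\sqrt{g/(\pi e)}<0.35\sqrt g.
\end{equation}

\subsubsection{Choice of $B$.}
\begin{lemma}\label{lem:B}
For large $g$ and every type, some $B\in\frac14\SL_g(\R)$ satisfies (\ref{eq:UV}).
\end{lemma}
\begin{proof}
The matrix $\Delta$ is a scalar multiple of an integer matrix. The stabilizers of $\Z^g$ and $\Delta^{-1}\Z^g$ in $\SL_g(\R)$ are therefore commensurable, and the quotient of $\SL_g(\R)$ by their intersection carries an invariant probability measure. Draw the coset of $B_0$ from this measure.

Both $W_1=B_0\Z^g$ and $W_2=B_0\Delta^{-1}\Z^g$ have the invariant distribution in \ref{F5}, as do their duals. With $B=B_0/4$,
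\[
V=W_1/4,\qquad V^*=4W_1^*,\qquad U^*=W_2/4,\qquad U=4W_2^*.
\]
A ball of radius $\sqrt g/5$ in $\R^g$ has volume at most $(2\pi e/25)^{g/2}$. By \ref{F5}, each of the first three inequalities in (\ref{eq:UV}) fails with probability at most this number. Also by \ref{F5}, the mean of $\vartheta(V^*)-1$ is $(e/4)^g$, so the fourth fails with probability at most $(e/4)^g$. The sum of these bounds tends to zero.
\end{proof}

We fix such a $B$ from now on.

\subsubsection{Choice of $S$.}
\begin{lemma}\label{lem:S}
For large $g$, some real symmetric matrix $S$ has the property in Step~\ref{step3}.
\end{lemma}
\begin{proof}
The symmetric matrices $S$ with $SV\subset U$ form a lattice in the space of all symmetric matrices. It has full rank, because it contains $(d_g/a)B^{-\top}XB^{-1}$ for every symmetric integer matrix $X$. The lattice $\Gamma_S$ depends only on the class of $S$ in the quotient torus. We draw this class uniformly, and write $\mathbb E$ for the expectation.

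Fix $p\in\mathcal P$ and write $s=s_p$. For a tuple $w=(w_1,\ldots,w_p)$ in a Euclidean space, define
\[
Q(w)=\min_z\Big\{|z|^2+\sum_{j=1}^p|w_j-z|^2\Big\}=\sum_{j=1}^p|w_j|^2-\frac1{p+1}\Big|\sum_{j=1}^pw_j\Big|^2.
\]
Let $N_p(S)$ be the number of tuples $\gamma\in\Gamma_S^p$ with linearly independent second components and $Q(\gamma)\le(p+1)\rho_p^2$. If the property in Step~\ref{step3} fails at $p$, then translating one of the $p+1$ points to the origin shows that $N_p(S)\ge1$. It is therefore enough to prove that $\sum_{p\in\mathcal P}\mathbb EN_p(S)<1$.

Since $\pi\rho_p^2/s^2=g$,
\begin{equation}\label{eq:Np}
N_p(S)\le e^{(p+1)g}\sum_{\substack{v\in V^p\\ \text{independent}}}e^{-\pi Q(v)/s^2}\sum_{u\in U^p}e^{-\pi Q(u+Sv)/s^2},
\end{equation}
where $Sv=(Sv_1,\ldots,Sv_p)$. The $p\times p$ matrix that defines $Q$ has determinant $1/(p+1)$, and its inverse defines the form
\[
Q^*(\xi)=\sum_j|\xi_j|^2+\Big|\sum_j\xi_j\Big|^2\ge\sum_j|\xi_j|^2.
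\]
For a lattice $W\subset\R^g$ and $y\in(\R^g)^p$, Poisson summation therefore gives
\begin{equation}\label{eq:poisson}
\sum_{w\in W^p}e^{-\pi Q(w+y)/s^2}=(p+1)^{g/2}\left(\frac{s^g}{\det W}\right)^p\sum_{\xi\in(W^*)^p}e^{-\pi s^2Q^*(\xi)}e^{2\pi i\sum_j\langle\xi_j,y_j\rangle}.
\end{equation}

Apply this with $W=U$ and $y=Sv$, where $v_1,\ldots,v_p$ are linearly independent with span $F$. The map $S\mapsto\exp(2\pi i\sum_j\langle\xi_j,Sv_j\rangle)$ is a character of our torus. Its mean is zero unless
\[
\sum_j(\xi_jv_j^\top+v_j\xi_j^\top)=0,
\]
in which case its mean is one. In that case, applying the displayed matrix to any $z\in F^\perp$ gives $\sum_j\langle\xi_j,z\rangle v_j=0$. By linear independence, every $\xi_j$ lies in $F$. Using $s\ge1/e$, we conclude that
\begin{equation}\label{eq:horizontal}
\mathbb E\sum_{u\in U^p}e^{-\pi Q(u+Sv)/s^2}\le(p+1)^{g/2}\left(\frac{s^g}{\det U}\right)^p\vartheta(U^*\cap F)^p.
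\end{equation}

We next bound $\vartheta(U^*\cap F)$. By (\ref{eq:UV}) and the packing bound, $U^*\cap F$ has at most $(2n+3)^p\le5^{pn^2}$ points of norm less than $(n+1)\sqrt g/20$, for each $n\ge1$. Since $\pi/(400e^2)>1/1000$ and $p\le g/2000$,
\[
\vartheta(U^*\cap F)\le1+\sum_{n\ge1}\left(5^pe^{-g/1000}\right)^{n^2}\le2
\]
for large $g$.

For the outer sum in (\ref{eq:Np}), apply (\ref{eq:poisson}) with $W=V$ and $y=0$. The last inequality in (\ref{eq:UV}) gives
\begin{equation}\label{eq:vertical}
\sum_{v\in V^p}e^{-\pi Q(v)/s^2}\le(p+1)^{g/2}\left(\frac{2s^g}{\det V}\right)^p.
\end{equation}
We now combine (\ref{eq:Np}), (\ref{eq:horizontal}) and (\ref{eq:vertical}). As $\det U\det V=1$ and $s^{2gp}=e^{-gp}g^{-2g}$,
\[
\mathbb EN_p(S)\le e^{(p+1)g}(p+1)^g\,4^p\,s^{2gp}=4^p\left(\frac{e(p+1)}{g^2}\right)^g\le\left(\frac{4e}{g}\right)^g.
\]
The set $\mathcal P$ has fewer than $g$ elements, so the sum over $p$ is less than one for large $g$.
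\end{proof}

\subsubsection{Counting the points in a ball.}
Fix $S$ as in Lemma~\ref{lem:S}. For $p\in\mathcal P$, let $\ell_p$ be the largest number of points of $\Gamma_S$ in a closed ball of radius $\rho_p$.

\begin{lemma}\label{lem:count}
For large $g$, we have $\ell_p\le15^p$ for all $p\in\mathcal P$. If $p$ and $2p$ both belong to $\mathcal P$, then $\ell_{2p}\le g^{378}\ell_p$.
\end{lemma}
\begin{proof}
Two points of $\Gamma_S$ with the same second component differ by an element of $U\times\{0\}$. By (\ref{eq:UV}) and (\ref{eq:srho}), $\lambda(U)>2\rho_p$. Distinct lattice points in a ball of radius $\rho_p$ therefore have distinct second components. These components lie in a ball of radius $\rho_p$, are at mutual distances at least $\sqrt g/20$, and span an affine subspace of dimension less than $p$. The packing bound gives $\ell_p\le15^p$.

For the second claim, let $T$ be a set of $\ell_{2p}$ lattice points in a ball of radius $\rho_{2p}$ with center $(z_1,z_2)$. We may assume that $|T|\ge2$. Let $F$ be the affine span of the second components of the points of $T$. Its dimension $k$ satisfies $1\le k<2p$. Replacing $z_2$ by its orthogonal projection onto $F$ does not increase the distance from the center to any point of $T$. We may thus assume that $z_2\in F$. All but at most one of the points of $T$ have a second component $v$ with $|v-z_2|\ge\sqrt g/40$.

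Define $b,h>0$ by $b^2=\rho_{2p}^2-\rho_p^2$ and $h=40b/\sqrt g$. By Step~\ref{step2},
\[
b^2\le\frac{g\log g}{\pi e\,p},\qquad h^2\le\frac{188\log g}{p}<\frac12.
\]
Let $\theta$ be a uniformly distributed unit vector parallel to $F$, and move the center to $(z_1,z_2+b\theta)$. If $\langle v-z_2,\theta\rangle\ge b$, then
\[
|v-z_2-b\theta|^2\le|v-z_2|^2-b^2.
\]
The corresponding point of $T$ then lies within distance $\rho_p$ of the new center.

When $|v-z_2|\ge\sqrt g/40$, this event has probability at least that of the cap $\{\theta_1\ge h\}$ on the unit sphere in $\R^k$. Let $\kappa_j$ be the volume of the unit ball in $\R^j$. The cap projects onto a ball of volume $\kappa_{k-1}(1-h^2)^{(k-1)/2}$, and the sphere has area $k\kappa_k\le2k\kappa_{k-1}$. The probability is therefore at least
\[
\frac{(1-h^2)^{(k-1)/2}}{2k}\ge\frac{e^{-2ph^2}}{4p}\ge\frac{g^{-376}}{4p}.
\]
The new ball always contains at most $\ell_p$ lattice points. Taking expectations gives $\ell_{2p}-1\le4p\,g^{376}\ell_p$, which implies the claim.
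\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
For large $g$, the smallest element of $\mathcal P$ is at most $800\log g$, and the largest element $P$ is at least $g/4000$. Iterating Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:ellP}
\ell_P\le15^{800\log g}\,g^{378\log_2g}=\exp(O(\log^2g)).
\end{equation}

The matrix $\tau_0=aB^\top(S+iI)B$ belongs to $\mathfrak H_g$. The map $z\mapsto a^{-1/2}B^{-\top}z$ carries its Hermitian form to the standard one. It carries $\tau_0\Z^g+D\Z^g$ to
\[
\{\sqrt a\,(u+Sv+iv):u\in U,\ v\in V\},
\]
which is isometric to $\sqrt a\,\Gamma_S$. Thus \ref{G2} holds at $\tau_0$ with radius $\sqrt a\,\rho_P$ and $\ell=\ell_P$.

For $\tau$ near $\tau_0$, consider the real linear map that sends the columns of $(\tau,D)$ to those of $(\tau_0,D)$. Its norm with respect to the two Hermitian forms is at most $e^{1/(2g)}$ on a neighborhood of $\tau_0$. On this neighborhood, \ref{G2} holds with $\ell=\ell_P$ and
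\[
\pi R^2=\pi a\rho_P^2e^{-1/g}=\frac{ga}{e}\exp\left(-\frac{2\log g}{P}-\frac1g\right).
\]
By \ref{F2} and Baire's theorem, the neighborhood contains a point at which \ref{G1} holds. Finally, (\ref{eq:stirling}) gives $\pi R^2\le\nu$ and
\[
\left(\frac{\nu}{\pi R^2}\right)^g\le e^2\sqrt g\;g^{8000}.
\]
Together with (\ref{eq:ellP}), this proves the theorem.
\end{proof}

\subsection{Sharpness of the parameter count (Theorem~\ref{thm:main})}\label{app:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first find one configuration that satisfies (\ref{eq:main}), and then pass to very general configurations.

\textit{Step 1: one point.} Let $g$ be large, and take $(A,L)$ from Theorem~\ref{thm:lattice}. Apply Lemma~\ref{lem:bound}(ii) with $c=\lceil\sqrt g\log g\rceil\le g-1$. By (\ref{eq:stirling}),
\[
\frac{\mu(L)}{\nu}\le\frac{e\log g}{\sqrt g}+\exp\left(\frac{C_0\log g}{\sqrt g}\right)\le1+C\,\frac{\log g}{\sqrt g}.
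\]
For the finitely many remaining $g\ge2$, take any $(A,L)$ that satisfies \ref{G1}. Lemma~\ref{lem:bound}(i) gives $\mu(L)\le e\nu$, so the same bound holds after enlarging $C$. The constant $C$ does not depend on the type.

\textit{Step 2: $r$ points.} Let $(\Lambda_0,\omega)$ be a lattice of rank $2g$ with an alternating form of type $D$. Divide one basis vector by $r$ to obtain a lattice $\Lambda_1\supset\Lambda_0$ of index $r$. The form $r\omega$ is integral on $\Lambda_1$, of some type $D'$.

Let $(A',L')$ be the polarized abelian variety of type $D'$ given by Step 1. Identify its period lattice and alternating form with $(\Lambda_1,r\omega)$. The Hermitian form of $L'$, divided by $r$, defines a polarization $L$ of type $D$ on $A=\C^g/\Lambda_0$. The isogeny $f:A\to A'$ has degree $r$, and
\[
f^*L'\equiv rL,\qquad (L')^g=r^{g-1}L^g.
\]
Let $x_1,\ldots,x_r$ be the points of $\ker f$. If $E\equiv mL$, then $f^*f_*E$ is the sum of the translates of $E$ by $\ker f$. Hence $f_*E\equiv mL'$. Since $f$ is \'etale,
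\[
\sum_{i=1}^r\mult_{x_i}E=\mult_0f_*E\le m\,\mu(L')\le mr\left(\frac{L^g}{r}\right)^{1/g}\left(1+C\,\frac{\log g}{\sqrt g}\right).
\]
Thus (\ref{eq:main}) holds for this configuration.

\textit{Step 3: very general configurations.} Fix $m$, and fix nonnegative integers $m_1,\ldots,m_r$ whose average exceeds the right side of (\ref{eq:main}). Let $\mathcal W\subset\mathfrak H_g\times(\C^g)^r$ be the set of configurations for which some effective $E\equiv mL$ has $\mult_{x_i}E\ge m_i$ for all $i$.

By \ref{F1}, a configuration belongs to $\mathcal W$ exactly when, for some $y\in A$, a nonzero section of $mL$ vanishes to order at least $m_i$ at each $x_i+y$. The classical theta functions give a basis of these sections that varies holomorphically with $\tau$. The existence of such a section is therefore a rank condition, which is closed and analytic in $(\tau,x_1,\ldots,x_r,y)$. The projection that forgets $y$ is proper, so Remmert's theorem shows that $\mathcal W$ is a closed analytic subset.

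By Step 2, $\mathcal W$ is a proper subset. There are countably many choices of $(m,m_1,\ldots,m_r)$, and (\ref{eq:main}) holds outside the union of the corresponding sets.

For the final assertion, the parameter count gives $\mu(\Theta)\ge(g!)^{1/g}$, and (\ref{eq:stirling}) gives $(g!)^{1/g}=g/e+O(\log g)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
Requiring multiplicity at least $mt_i$ at each $x_i$ imposes at most
\[
\sum_{i=1}^r\binom{\lceil mt_i\rceil+g-1}{g}=\frac{m^g\|t\|_g^g}{g!}+O(m^{g-1})
\]
linear conditions. If $\|t\|_g<\nu$, this is less than $h^0(mL)$ for large $m$, so $t$ is attainable.

Conversely, for a very general configuration, Theorem~\ref{thm:main} applies to every nonempty subset of the points. Let $t$ be attainable, and reorder the points so that $t_1\ge\cdots\ge t_r$. Applying the theorem to the first $j$ points gives
\[
t_j\le\nu\,j^{-1/g}\left(1+C\,\frac{\log g}{\sqrt g}\right).
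\]
Summing the $g$-th powers and using $\sum_{j\le r}1/j\le1+\log r$ completes the proof.
\end{proof}

\end{document}
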